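\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\title{Large holes in the free Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study large empty regions in the ground state of free fermions in dimension $d\ge2$. Let a set $\Lambda$ and the Fermi sea $\Omega$ have Lipschitz boundaries, and let one of them be convex. We prove that $R\Lambda$ is empty with probability $\exp(-(\kappa+o(1))R^{d+1})$, and that the number of particles in $R\Lambda$ has large deviations at the same speed. For two unit balls $\kappa=2/((d+1)^2d!)$, which proves predictions of Torquato, Scardicchio and Zachary and of Gouraud, Le Doussal and Schehr. On every closed Riemannian manifold, the covering radius of $n$ free fermions is then shown to be asymptotic to an explicit multiple of $n^{-1/d}(\log n)^{1/(d+1)}$, with Gumbel fluctuations.
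\end{abstract}

\section{Introduction}

How unlikely is a large hole in a gas of free fermions, and how large is the largest hole in a big sample? On the line, the ground state of the gas is the sine process of random matrix theory, and both answers are known. In higher dimension the first question has been treated in the physics literature, for spherical holes, and we know of no result on the second. This paper answers the first question at logarithmic order, for holes of general shape. It answers the second down to the limit law, on an arbitrary closed manifold.

Dyson \cite{Dy} predicted that the determinantal process with kernel $\sin(x-y)/(\pi(x-y))$ leaves $(-R,R)$ empty with probability $\exp(-(\frac12+o(1))R^2)$. Widom \cite{Wi} proved this, and Deift, Its and Zhou \cite{DIZ} treated unions of intervals. Ben Arous and Bourgade \cite{BB} showed how to pass from one gap to the largest gap. Their method uses the negative correlation of vacuum events and a comparison of Fredholm determinants in Hilbert--Schmidt norm. It gives the first order of the largest gaps of the circular and Gaussian unitary ensembles. Feng and Wei \cite{FW} then found the Gumbel fluctuations, which Charlier \cite{Ch} extended to unitary invariant ensembles.

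In dimension $d$, the gas with a bounded Fermi sea $\Omega\subset\RR^d$ is the determinantal point process $X_\Omega$ with kernel
\[
K_\Omega(x-y)=\frac1{(2\pi)^d}\int_\Omega e^{\ii\xi\cdot(x-y)}\,\dd\xi .
\]
For $\Omega$ a ball, Torquato, Scardicchio and Zachary \cite{TSZ} predicted in 2008 that a ball of radius $R$ is empty with probability about $\exp(-\kappa R^{d+1})$. Gouraud, Le Doussal and Schehr \cite{GLS} factored this probability over angular momenta and obtained the value of $\kappa$ by a Coulomb gas computation. That work was recently extended to positive temperature \cite{DLS}. To our knowledge no proof has appeared, and the factorization is not available for other shapes. Largest gaps in dimension two have been studied for the spherical and Ginibre ensembles \cite{AZ,LO,Mo}. These are different processes, with rapidly decaying kernels and holes of cost $R^4$.

The exponent $d+1$ has a simple explanation. The hole probability is $\prod(1-\mu_i)$, where the $\mu_i$ are the eigenvalues of the kernel restricted to the hole. About $R^d$ of them should be within $e^{-cR}$ of $1$. The difficulty is to show that the exponents $c$ have a limiting distribution. The Widom--Sobolev trace asymptotics \cite{So} do not see this scale, and no Riemann--Hilbert problem is known for general shapes.

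We treat one hole in Section \ref{sec:one}. On a large torus, the existence of the limit follows from multiplying extremal trigonometric polynomials, an idea due to Zaharjuta \cite{Za}. Band-limited multipliers then remove the periodicity at a small exponential cost. The largest hole is treated in Section \ref{sec:largest}, by the method of \cite{BB}. To reach the limit law we sharpen both of its ingredients, and we show that the particles bordering a large spherical hole behave like a Poisson process.

\subsection{The Euclidean gas}

Throughout, $d\ge2$. We write $X(S)$ for the number of points of $X$ in $S$, and $B_R$ for the open ball of radius $R$ centered at $0$. We set $B=B_1$ and $\omega_d=|B|$. Call a pair $(\Lambda,\Omega)$ \emph{admissible} if both are nonempty bounded open sets with Lipschitz boundary, and at least one of them is convex. The mean of $X_\Omega(R\Lambda)$ is $a_0R^d$, where $a_0=|\Lambda||\Omega|/(2\pi)^d$.

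\begin{theorem}\label{thm:ldp}
Let $(\Lambda,\Omega)$ be admissible. There is a convex function $I:[0,\infty)\to[0,\infty)$, vanishing only at $a_0$, such that
\[
\lim_{R\to\infty}\frac1{R^{d+1}}\log\Prob\bigl(X_\Omega(R\Lambda)=k_R\bigr)=-I(a)
\]
for all integers $k_R\ge0$ with $k_R/R^d\to a$. In particular, with $\kappa(\Lambda,\Omega)=I(0)\in(0,\infty)$,
\[
\Prob\bigl(X_\Omega(R\Lambda)=0\bigr)=\exp\bigl(-(\kappa(\Lambda,\Omega)+o(1))R^{d+1}\bigr).
\]
\end{theorem}

Thus a convex hole may be combined with a disconnected Fermi sea, and a convex sea with several holes. We have no closed formula for $\kappa(\Lambda,\Omega)$ in general, and we leave open the case of two nonconvex sets. For balls, put
\[
H(R)=-\log\Prob\bigl(X_B(B_R)=0\bigr),\qquad \kappa_d=\frac2{(d+1)^2\,d!},\qquad h(R)=(d+1)\kappa_dR^d .
\]

\begin{theorem}\label{thm:ball}
As $R\to\infty$, $H(R)\sim\kappa_dR^{d+1}$. Moreover, uniformly in $|t|\le1$,
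\begin{equation}\label{eq:incr}
H(R+t)-H(R)=(1+o(1))\,h(R)\,t .
\end{equation}
\end{theorem}

The constant $\kappa_d$ is the one found in \cite{GLS}, and our proof starts from the same factorization. An extremal formula for the factors controls their sum and gives \eqref{eq:incr}, which we need for the fluctuations. Theorem \ref{thm:ldp} already determines the largest hole to first order.

\begin{cor}\label{cor:box}
Let $(\Lambda,\Omega)$ be admissible, with $\Lambda$ convex and $0\in\Lambda$. Let $\mathcal R_L$ be the supremum of the $R$ such that $X_\Omega(x+R\Lambda)=0$ for some $x\in[0,L]^d$. As $L\to\infty$,
\[
\Bigl(\frac{\kappa(\Lambda,\Omega)}{d\log L}\Bigr)^{1/(d+1)}\mathcal R_L\longrightarrow1\quad\text{in probability}.
\]
\end{cor}

\subsection{The harmonic ensemble}

Let $M$ be a smooth compact connected Riemannian manifold of dimension $d$, without boundary. Let $(\phi_j)$ be a real orthonormal basis of Laplace eigenfunctions, with eigenvalues $\lambda_j^2$. The harmonic ensemble $X_\lambda$ is the determinantal process with kernel
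\[
E_\lambda(x,y)=\sum_{\lambda_j\le\lambda}\phi_j(x)\phi_j(y).
\]
It is the ground state of $n=\#\{j:\lambda_j\le\lambda\}$ free fermions on $M$. On spheres, its energy, discrepancy and separation were studied in \cite{BMO}. We consider its covering radius
\[
\rho_\lambda=\max_{x\in M}\dist(x,X_\lambda).
\]
For large $\lambda$, let $R_\lambda$ be the largest solution of
\begin{equation}\label{eq:center}
\alpha_d\vol(M)\lambda^d\,h(R)^d\,e^{-H(R)}=1,\qquad\text{where }\ \alpha_d=\omega_d\Bigl(\frac{\omega_{d-1}}{2d\,\omega_d}\Bigr)^d .
\end{equation}
By Theorem \ref{thm:ball}, $R_\lambda\sim(d\log\lambda/\kappa_d)^{1/(d+1)}$.

\begin{theorem}\label{thm:gumbel}
For every $z\in\RR$,
\[
\lim_{\lambda\to\infty}\Prob\bigl(h(R_\lambda)(\lambda\rho_\lambda-R_\lambda)\le z\bigr)=\exp(-e^{-z}).
\]
\end{theorem}

The manifold enters only through its dimension and its volume. As in the work of Feng and Muirhead on Gaussian zeros \cite{FM}, the centering is defined through the exact hole probability. An elementary centering would require an expansion of $H$ up to $o(1)$, which we do not prove. The first order is explicit.

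\begin{cor}\label{cor:cover}
For every $p>0$, as $\lambda\to\infty$,
\[
\frac{n^{1/d}}{(\log n)^{1/(d+1)}}\,\rho_\lambda\ \xrightarrow{\ \mathrm L^p\ }\ \frac{(\omega_d\vol(M))^{1/d}}{2\pi\,\kappa_d^{1/(d+1)}} .
\]
\end{cor}

On the unit two-dimensional sphere this reads $\sqrt n\,\rho_\lambda\sim(9\log n)^{1/3}$. The corresponding power of $\log n$ is $1/2$ for independent points \cite{Ja} and $1/4$ for the spherical ensemble \cite{AZ}.

\subsection{Time--frequency localization}

Let $1>\mu_1\ge\mu_2\ge\dots>0$ be the eigenvalues of $K_\Omega$ on $\mathrm L^2(R\Lambda)$. They measure how well functions with spectrum in $\Omega$ can concentrate on $R\Lambda$. For two intervals, Slepian \cite{Sl2} described them on the exponential scale; see \cite{BK,Ku} for rigorous results. For general domains there are bounds on the number of eigenvalues away from $0$ and $1$; see, for example, \cite{MRS}. We obtain a limit law, from which Theorem \ref{thm:ldp} follows. Set
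\[
w_i=\frac{\mu_i}{1-\mu_i},\qquad N_R(s)=\#\{i:w_i>e^{sR}\}.
\]

\begin{theorem}\label{thm:spec}
Let $(\Lambda,\Omega)$ be admissible. There is a nonincreasing function $\cN:\RR\to[0,\infty)$ such that $R^{-d}N_R(s)\to\cN(s)$ at each of its continuity points. It vanishes for large $s$, tends to infinity as $s\to-\infty$, and is continuous at $0$ with $\cN(0)=a_0$.
\end{theorem}

The rate function in Theorem \ref{thm:ldp} is
\begin{equation}\label{eq:rate}
I(a)=\sup_{s\in\RR}\int_0^s(\cN(u)-a)\,\dd u .
\end{equation}

\section{One large hole}\label{sec:one}

\subsection{Localization operators}

We write $\|f\|_S$ for the norm in $\mathrm L^2(S)$, and $\PW(\Omega)$ for the space of functions in $\mathrm L^2(\RR^d)$ whose Fourier transform vanishes off $\Omega$. Constants $c,C$ may change from line to line.

The $\mu_i$ are the squared singular values of the kernel $(2\pi)^{-d/2}e^{\ii x\cdot\xi}$ on $R\Lambda\times\Omega$. They do not change if we exchange the two sets, translate one of them, or move a dilation from one to the other. Until Section \ref{sec:ball} we therefore work with the pair $(\Lambda,R\Omega)$, and assume that
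\[
\Omega\text{ is convex},\qquad 0\in\Omega\subset B,\qquad \Lambda\subset B_b\ \text{ with }b\ge1 .
\]
Convexity gives $R\Omega+R'\Omega=(R+R')\Omega$.

We have $\sum\mu_i=a_0R^d$ and, by Plancherel's formula and dominated convergence,
\[
\sum\mu_i^2=R^d\int|K_\Omega(u)|^2\,|\Lambda\cap(\Lambda+u/R)|\,\dd u=(a_0+o(1))R^d .
\]
Since $|\mathbf 1_{\mu>1/2}-\mu|\le2\mu(1-\mu)$ on $[0,1]$, this gives the classical estimate
\begin{equation}\label{eq:landau}
N_R(0)=(a_0+o(1))R^d .
\end{equation}
It holds for any bounded open set $\Lambda$.

We now introduce a periodic model. For $2b\le L<\infty$, let
\[
Q_L=[-\pi L,\pi L)^d,\qquad F_L=Q_L\setminus\Lambda,\qquad e_p(x)=e^{\ii p\cdot x/L},
\]
and let $\cP_L(R)$ be the span of the $e_p$ with $p\in\ZZ^d\cap LR\Omega$. For $L=\infty$, let $Q_\infty=\RR^d$, $F_\infty=\RR^d\setminus\Lambda$ and $\cP_\infty(R)=\PW(R\Omega)$. Let $N_{L,R}(s)$ be the largest dimension of a subspace of $\cP_L(R)$ whose nonzero elements all satisfy
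\begin{equation}\label{eq:conc}
\|f\|_\Lambda^2>e^{sR}\|f\|_{F_L}^2 .
\end{equation}
By the min--max principle, $N_{\infty,R}=N_R$. For fixed $s$ we use the two norms
\[
|f|_R=\bigl(\|f\|_{F_L}^2+e^{-sR}\|f\|_\Lambda^2\bigr)^{1/2},\qquad
[f]_R=\max\Bigl(\sup_{F_L}|f|,\ e^{-sR/2}\sup_\Lambda|f|\Bigr).
\]

\begin{lem}[Remez and Nikolskii inequalities]\label{lem:remez}
There is $s_0>0$, depending only on $\Lambda$, with the following property. For each $s$, all large $R$, all $L\in[2b,\infty]$ and all $f\in\cP_L(R)$,
\[
\|f\|_\Lambda^2\le e^{s_0R}\|f\|_{F_L}^2,\qquad [f]_R\le C_sR^d\,|f|_R .
\]
In particular $N_{L,R}(s_0)=0$.
\end{lem}

\begin{proof}
Let $m_*=\sup_{\RR^d}|f|$ and $m_F=\sup_{F_L}|f|$. Fix $A\ge300eb$ and put $D=\lceil AR\rceil$. By Bernstein's inequality, the $j$th derivative of $f$ along a unit vector is at most $R^jm_*$. Hence the Taylor polynomial $P$ of degree $D$ of $f$ at a point $x$ satisfies
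\[
|f-P|\le\frac{(3bR)^{D+1}}{(D+1)!}\,m_*\le100^{-D}m_*
\]
within distance $3b$ of $x$.

If $x\in\Lambda$ and $|v|=1$, the segment $\{x+tv:2b\le t\le3b\}$ lies in $F_L$. By Chebyshev's inequality for polynomials, $|f(x)|=|P(x)|$ is at most $10^D$ times the maximum of $|P|$ on this segment. Thus $m_*\le10^Dm_F+10^{-D}m_*$, and $m_*\le2\cdot10^Dm_F$.

Since $\partial\Lambda$ is Lipschitz, every $x\in\Lambda$ is the vertex of a truncated cone $\Gamma\subset\Lambda$ of fixed shape and diameter at most $1$. Likewise, every $x\in F_L$ is the vertex of such a cone avoiding $\Lambda$ and its periodic copies. Markov's inequality on the convex set $\Gamma$ shows that $|P|$ exceeds half its maximum on a subset of volume $cD^{-2d}$. Hence $|P(x)|\le CD^d\|P\|_\Gamma$, and
\[
\sup_S|f|\le CD^d\bigl(\|f\|_S+10^{-D}m_F\bigr)\qquad\text{for }S=F_L\text{ and }S=\Lambda .
\]
For large $R$, the case $S=F_L$ gives $m_F\le CD^d\|f\|_{F_L}$. With $A=300eb$, the bound on $m_*$ then gives the first inequality. For the second, take also $A\ge|s|$ and use the case $S=\Lambda$.
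\end{proof}

\subsection{The torus: Growth of Gram determinants}

The next lemma is a version of Zaharjuta's theorem on the transfinite diameter \cite{Za}. Related results for line bundles and convex bodies are in \cite{BBL,BeBo,CM}, and Berman \cite{Be} applied this theory to macroscopic deviations of determinantal processes. We give a short proof of the form we need.

\begin{lem}[Superadditivity]\label{lem:torus}
For $L<\infty$ and $s\in\RR$, the quantity $R^{-d}\int_s^\infty N_{L,R}(u)\,\dd u$ has a finite limit as $R\to\infty$.
\end{lem}

\begin{proof}
Constants may depend on $L$ and $s$. Let $G_R(s)$ be the Gram determinant of the basis $(e_p)$ of $\cP_L(R)$ for the norm $|\cdot|_R$. Let $\tilde w_i$ be the eigenvalues of the form $\|f\|_\Lambda^2$ relative to $\|f\|_{F_L}^2$. There are $O(R^d)$ of them, all at most $e^{s_0R}$. Therefore
\begin{align*}
\log\frac{G_R(s)}{G_R(s_0)}=\sum_i\log\frac{1+e^{-sR}\tilde w_i}{1+e^{-s_0R}\tilde w_i}
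&=\sum_i(\log\tilde w_i-sR)_++O(R^d)\\
&=R\int_s^\infty N_{L,R}(u)\,\dd u+O(R^d).
\end{align*}
It suffices to show that $R^{-d-1}\log G_R(s)$ converges for every $s$.

Order $\ZZ^d$ lexicographically. Say that $f$ has leading term $e_p$ if $f-e_p$ is a combination of the $e_q$ with $q<p$. For $p\in\ZZ^d\cap LR\Omega$, set
\[
t_R(p)=\frac{|s|R}2-\log\min\bigl\{[f]_R:\ f\in\cP_L(R)\text{ has leading term }e_p\bigr\},
\]
and let $S(R)=\sum_pt_R(p)$. The function $e_p$ is a competitor, and every competitor has $\sup|f|\ge1$. Hence $0\le t_R(p)\le|s|R$. The Gram--Schmidt procedure and Lemma \ref{lem:remez} give
\[
\log G_R(s)=|s|R\,\#(\ZZ^d\cap LR\Omega)-2S(R)+O(R^d\log R).
\]
So we must show that the bounded function $S(R)/R^{d+1}$ converges.

Leading terms multiply, $\cP_L(R)\cP_L(R')\subset\cP_L(R+R')$, and $[fg]_{R+R'}\le[f]_R[g]_{R'}$. Consequently
\begin{equation}\label{eq:super}
t_{R+R'}(p+p')\ge t_R(p)+t_{R'}(p').
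\end{equation}
Taking $p'=0$ shows that $t_R(p)$ is nondecreasing in $R$.

Fix $1\le r\le R$ and let $m=\lfloor R/r\rfloor$. Call $q\in\ZZ^d$ inner if $q+\{-1,0,1\}^d\subset Lr\Omega$. Put $t^\circ(q)=t_r(q)$ if $q$ is inner and $t^\circ(q)=0$ otherwise, so that $\sum_qt^\circ(q)=S(r)-O(r^d)$. For $p\in\ZZ^d$ define, coordinate by coordinate,
\[
p^{(j)}=\Bigl\lfloor\frac{p+(j,\dots,j)}m\Bigr\rfloor,\qquad0\le j<m .
\]
These $m$ points sum to $p$, and their coordinates differ by at most $1$. If one of them is inner, they all lie in $Lr\Omega$. In that case $p\in LR\Omega$, and \eqref{eq:super} gives $t_R(p)\ge\sum_jt^\circ(p^{(j)})$. Each map $p\mapsto p^{(j)}$ is exactly $m^d$-to-one. Summing over $p$, we get
\[
S(R)\ge m^{d+1}\bigl(S(r)-O(r^d)\bigr).
\]
Hence $\liminf_RS(R)/R^{d+1}\ge S(r)/r^{d+1}-O(1/r)$. Taking the upper limit in $r$ completes the proof.
\end{proof}

\subsection{The Euclidean space: Removing the periodicity}

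We must now exchange the limits $R\to\infty$ and $L\to\infty$. The tool is the multiplier
\[
g(x)=\prod_{j=1}^d\Bigl(\frac{\sin(x_j/L)}{x_j/L}\Bigr)^m,\qquad m\ge2 .
\]
Its spectrum lies in $[-m/L,m/L]^d$. On the cell $Q_L+2\pi Lk$, $k\in\ZZ^d$, we have $|x_j|\ge\pi L|k_j|$. Also $\sin(u)/u\ge e^{-u^2/2}$ for $|u|\le1$. Therefore
\begin{equation}\label{eq:g}
|g|\le1,\qquad\inf_\Lambda|g|\ge e^{-mb^2/(2L^2)},\qquad
\gamma:=\sum_{k\ne0}\ \sup_{Q_L+2\pi Lk}|g|\le C\pi^{-m}.
\end{equation}

\begin{lem}[Transfer]\label{lem:transfer}
Let $s'<s$, and let $\eps\in(0,1)$ satisfy $(1+\eps)s'<s-\eps$. For all large finite $L$ and all large $R$,
\[
N_{L,R}(s)\le N_{(1+\eps)R}(s'),\qquad N_R(s)\le N_{L,(1+\eps)R}(s').
\]
\end{lem}

\begin{proof}
Take $m=\lceil(|s|+1)R\rceil$. For large $L$ and $R$, the spectrum of $g$ lies in $\eps R\Omega$, we have $|g|\ge e^{-\eps R/4}$ on $\Lambda$, and $\gamma\le e^{-(|s|+1)R}$. Consider the two linear maps
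\begin{align*}
\cP_L(R)&\to\cP_\infty((1+\eps)R),& f&\mapsto\tilde f=fg,\\
\cP_\infty(R)&\to\cP_L((1+\eps)R),& f&\mapsto\tilde f=\textstyle\sum_k(fg)(\cdot+2\pi Lk).
\end{align*}
The second has the stated range by Poisson summation.

In either case let $u=\|f\|_\Lambda$, and let $v$ be the norm of $f$ on $F_L$ or $F_\infty$, according to the space containing $f$. Define $\tilde u,\tilde v$ from $\tilde f$ in the same way, and normalize $u^2+v^2=1$. By \eqref{eq:g},
\[
\tilde u\ge e^{-\eps R/4}u-\gamma,\qquad\tilde v\le v+\gamma .
\]
Suppose that $u>e^{sR/2}v$. Then $u\ge e^{-|s|R/2}/2$, so $\gamma\le2e^{-R-|s|R/2}u$. For large $R$ this gives
\[
\tilde u\ge\tfrac12e^{-\eps R/4}u>0,\qquad\tilde v\le2e^{-sR/2}u,
\]
and hence $\tilde u^2>e^{s'(1+\eps)R}\tilde v^2$. Each map is thus injective on any subspace where \eqref{eq:conc} holds, and the image satisfies \eqref{eq:conc} with parameters $s'$ and $(1+\eps)R$.
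\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Let $\cN(s)$ and $\cN_-(s)$ be the upper and lower limits of $R^{-d}N_R(s)$. Take $s'<u'<u<s$, then $\eps$ small, then $L$ large. Lemmas \ref{lem:torus} and \ref{lem:transfer} and monotonicity give
\[
(1+\eps)^{-d}\cN(s)\le\lim_{R\to\infty}\frac{R^{-d}}{u-u'}\int_{u'}^uN_{L,R}(t)\,\dd t\le(1+\eps)^d\cN_-(s').
\]
So $\cN$ is finite, and $\cN(s)\le\cN_-(s')$ whenever $s'<s$. It follows that $\cN_-=\cN$ at the continuity points of $\cN$. Lemma \ref{lem:remez} gives $\cN(s_0)=0$, and \eqref{eq:landau} gives $\cN(0)=a_0$.

We next prove continuity at $0$. Let $\Lambda',\Lambda''$ be bounded open sets with $\overline{\Lambda'}\subset\Lambda''$, and let $\eps\in(0,1)$. Approximating a bump function uniformly, we find a bounded function $\chi$ with compact spectrum such that $|\chi|\ge e$ on $\Lambda'$ and $|\chi|\le1$ off $\Lambda''$. For small $\eta>0$, multiplication by $\chi^{\lfloor2\eta R\rfloor}$ maps $\PW(R\Omega)$ into $\PW((1+\eps)R\Omega)$. Indicating the hole by a superscript, we get for large $R$
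\[
N_R^{\Lambda'}(0)\le N_R^{\Lambda'}(-\eta)\le N_{(1+\eps)R}^{\Lambda''}(\eta)\le N_{(1+\eps)R}^{\Lambda''}(0).
\]
Apply this once with $\Lambda''=\Lambda$ and once with $\Lambda'=\Lambda$. By \eqref{eq:landau},
\[
\cN(0+)\ge(1+\eps)^{-d}a_0\frac{|\Lambda'|}{|\Lambda|},\qquad\cN(0-)\le(1+\eps)^da_0\frac{|\Lambda''|}{|\Lambda|}.
\]
Since $|\partial\Lambda|=0$, both one-sided limits equal $a_0$.

Finally, let $A\ge1$ and $m=\lceil AR\rceil$. Fix $L$ so large that the spectrum of $g$ lies in $R\Omega$. If $P$ is a polynomial of degree less than $m$ in each variable, then $Pg\in\PW(R\Omega)$. The inequalities of Chebyshev and Markov on a cube inside $\Lambda$ give
\[
|P(x)|\le C^m\|P\|_\Lambda\prod_j(1+|x_j|)^{m-1},\qquad\text{while}\quad|g(x)|\le\prod_j\Bigl(\frac{2L}{1+|x_j|}\Bigr)^m .
\]
With \eqref{eq:g}, this yields $\|Pg\|_{\RR^d}\le C_L^m\|Pg\|_\Lambda$ on a space of dimension $m^d$. Hence $\cN_-(s)\ge A^d$ for sufficiently negative $s$.
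\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
The variable $X_\Omega(R\Lambda)$ is distributed as a sum of independent Bernoulli variables with means $\mu_i$; see \cite{HKPV}. Thus
\begin{equation}\label{eq:bern}
\Prob\bigl(X_\Omega(R\Lambda)=k\bigr)=\frac{\Sigma_k}{\prod_i(1+w_i)},\qquad\Sigma_k=\sum_{i_1<\dots<i_k}w_{i_1}\cdots w_{i_k}.
\end{equation}
By Theorem \ref{thm:spec}, Lemma \ref{lem:remez} and bounded convergence,
\[
\Psi_R(s):=\frac1{R^{d+1}}\sum_i(\log w_i-sR)_+=\frac1{R^d}\int_s^\infty N_R(u)\,\dd u\longrightarrow\Psi(s):=\int_s^\infty\cN(u)\,\dd u,
\]
locally uniformly in $s$.

The Taylor polynomial of degree $D$ of $e^{\ii x\cdot\xi}$ is a kernel of rank at most $(D+1)^d$. Since $|x\cdot\xi|\le bR$ on $\Lambda\times R\Omega$,
\[
\sum_{i>(D+1)^d}\mu_i\le a_0R^d\Bigl(\frac{(bR)^{D+1}}{(D+1)!}\Bigr)^2 .
\]
For fixed $s$, the right side is at most $e^{-(|s|+1)R}$ when $D$ is a large multiple of $R$. Hence
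\begin{equation}\label{eq:laplace}
\sum_i\log(1+e^{-sR}w_i)=R^{d+1}\Psi_R(s)+O(R^d).
\end{equation}
With $s=0$, this evaluates the denominator in \eqref{eq:bern}.

Write $k=k_R$. For each $s$ we have $\Sigma_k\le e^{sRk}\prod_i(1+e^{-sR}w_i)$. So \eqref{eq:laplace} gives
\[
\limsup_{R\to\infty}R^{-d-1}\log\Sigma_k\le\inf_s\,(\Psi(s)+as).
\]
We prove the matching lower bound. Along values of $R$ with $k=0$, both sides vanish. If $k\ge1$, put $s_R=R^{-1}\log w_k$. This stays bounded, since $N_R(s_0)=0$ and $\cN_-(-\infty)=\infty$. Moreover
\[
R^{-d-1}\log\Sigma_k\ge R^{-d-1}\sum_{i\le k}\log w_i=\Psi_R(s_R)+\frac{k}{R^d}\,s_R=\Psi(s_R)+as_R+o(1).
\]
The limit in the theorem therefore exists, with $I(a)=\Psi(0)-\inf_s(\Psi(s)+as)$. This is \eqref{eq:rate}, so $I$ is convex and nonnegative. It is finite because $\cN(s_0)=0$ and $\cN(-\infty)=\infty$. It vanishes exactly at $a_0$ because $\cN$ is nonincreasing and continuous at $0$.
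\end{proof}

\subsection{The ball: Bessel determinants}\label{sec:ball}

From now on $\Omega=B$. We recall the decomposition into angular momenta \cite{GLS,Sl1}. For $\nu\in\{0,\frac12,1,\dots\}$, let $\cB_\nu$ be the space of even entire functions of exponential type at most $1$ which lie in $\mathrm L^2((0,\infty),r^{2\nu+1}\dd r)$. By the Bochner--Hecke and Paley--Wiener theorems, $\PW(B)$ is the orthogonal sum of the spaces
\[
\{Y(x)g(|x|):g\in\cB_\nu\},\qquad\nu=\ell+d/2-1,\quad\ell\ge0,
\]
where $Y$ runs over an orthogonal basis of the homogeneous harmonic polynomials of degree $\ell$. This basis has $m_\ell\sim2\ell^{d-2}/(d-2)!$ elements. The spaces are also orthogonal on every centered ball. Hence
\begin{equation}\label{eq:sectors}
H(R)=\sum_{\ell\ge0}m_\ell H_{\ell+d/2-1}(R),\qquad H_\nu(R)=-\log\det A_R,
\end{equation}
where $A_R$ is the operator on $\cB_\nu$ with quadratic form $\int_R^\infty|g|^2r^{2\nu+1}\dd r$. In the variable $x=r^2$, $e^{-H_\nu(R)}$ is the gap probability on $(0,R^2)$ of the Bessel kernel $\frac14\int_0^1J_\nu(\sqrt{tx})J_\nu(\sqrt{ty})\,\dd t$.

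We use two known results. Let $\mathcal L_R$ be the length of the longest increasing subsequence of a uniform permutation whose size is Poisson with mean $R^2/4$. First, for integers $\nu\ge0$,
\begin{equation}\label{eq:lis}
e^{-H_\nu(R)}=\Prob(\mathcal L_R\le\nu).
\end{equation}
This combines formulas of Gessel and of Forrester and Hughes; see \cite{BF}. In particular $H_0(R)=R^2/4$. Second, by Sepp\"al\"ainen's lower tail theorem \cite{Se}, for $0<a<1$,
\begin{equation}\label{eq:sepp}
-\frac1{R^2}\log\Prob(\mathcal L_R\le aR)\longrightarrow\varphi(a):=\frac14-a+\frac34a^2-\frac{a^2}2\log a .
\end{equation}

\begin{lem}[Monotonicity]\label{lem:mono}
The quantity $H_\nu'(R)/R$ is nonincreasing in $\nu$ and nondecreasing in $R$. Moreover, for $f\in\PW(B)$ and $0\le R\le R'$,
\begin{equation}\label{eq:shell}
\|f\|^2_{\RR^d\setminus B_{R'}}\ge e^{-(R'^2-R^2)/4}\,\|f\|^2_{\RR^d\setminus B_R}.
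\end{equation}
\end{lem}

\begin{proof}
Let $k_r\in\cB_\nu$ represent evaluation at $r$. Then $A_R=\Id-\int_0^Rk_r\otimes k_r\,r^{2\nu+1}\dd r$. This operator is invertible, being an injective compact perturbation of the identity. Differentiating the determinant gives
\begin{equation}\label{eq:christ}
H_\nu'(R)=R^{2\nu+1}\langle k_R,A_R^{-1}k_R\rangle=\sup_{g\in\cB_\nu\setminus\{0\}}\frac{R^{2\nu+1}|g(R)|^2}{\int_R^\infty|g|^2r^{2\nu+1}\dd r}.
\end{equation}
The substitution $G(t)=g(\sqrt{R^2+t^2})$ is a bijection of $\cB_\nu$. Indeed, it and its inverse preserve even entire functions, their type, and the integrability condition at infinity. Therefore
\[
\frac{H_\nu'(R)}R=\sup_{G\in\cB_\nu\setminus\{0\}}\frac{|G(0)|^2}{\int_0^\infty|G(t)|^2(1+t^2/R^2)^\nu\,t\,\dd t}.
\]
The weight is nondecreasing in $\nu$ and nonincreasing in $R$, and $\cB_\nu$ decreases with $\nu$. This proves the first claim.

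In particular $H_\nu'(r)\le H_0'(r)=r/2$. By \eqref{eq:christ}, the logarithmic derivative of $r\mapsto\int_r^\infty|g|^2t^{2\nu+1}\dd t$ is then at least $-r/2$. Integrating and summing over the angular momenta gives \eqref{eq:shell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
By Lemma \ref{lem:mono}, $H_\nu(R)$ is nonincreasing in $\nu$ and at most $R^2/4$. Let $\nu/R\to a>0$, with $\nu$ an integer or a half-integer. By \eqref{eq:lis}, \eqref{eq:sepp} and monotonicity, $R^{-2}H_\nu(R)$ tends to $\varphi(a)$ if $a<1$, and to $\varphi(1)=0$ otherwise.

Counting increasing subsequences gives
\[
\Prob(\mathcal L_R\ge j)\le\frac{(R^2/4)^j}{j!^2}\le\Bigl(\frac e4\Bigr)^{2j}\qquad\text{for }j\ge2R .
\]
So the terms with $\nu\ge2R$ contribute $O(1)$ to \eqref{eq:sectors}. Bounded convergence applies to the other terms. Since $\varphi(1)=\varphi'(1)=0$ and $\varphi''(a)=\log(1/a)$, two integrations by parts give
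\[
\lim_{R\to\infty}\frac{H(R)}{R^{d+1}}=\frac2{(d-2)!}\int_0^1a^{d-2}\varphi(a)\,\dd a=\frac2{d!}\int_0^1a^d\log\frac1a\,\dd a=\kappa_d .
\]

By Lemma \ref{lem:mono}, the function $\Phi(x)=H(\sqrt x)$ is convex. Its one-sided derivatives at $x$ lie between its difference quotients on $[(1-\eps)x,x]$ and $[x,(1+\eps)x]$. As $\Phi(x)\sim\kappa_dx^{(d+1)/2}$, they are asymptotic to $\frac{d+1}2\kappa_dx^{(d-1)/2}$. Integrating from $R^2$ to $(R+t)^2$ gives \eqref{eq:incr}.
\end{proof}

We end this section with the cost of a slight enlargement of a spherical hole. Let $\sigma$ be the uniform probability measure on the unit sphere $\mathbb S^{d-1}$. For a function $\tau\ge0$ on this sphere, set
\[
B_{R,\tau}=\{r\theta:\theta\in\mathbb S^{d-1},\ 0\le r<R+\tau(\theta)\}.
\]

\begin{lem}[Poissonian boundary layer]\label{lem:layer}
As $R\to\infty$, uniformly in Borel functions $\tau:\mathbb S^{d-1}\to[0,R^{-3/2}]$,
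\[
-\log\Prob\bigl(X_B(B_{R,\tau})=0\bigr)=H(R)+(1+o(1))\,h(R)\int\tau\,\dd\sigma .
\]
\end{lem}

\begin{proof}
For a bounded Borel set $S$, let $T_S$ be the operator on $\PW(B)$ with quadratic form $\|f\|_S^2$. Put $A=\Id-T_{B_R}$. If $S\subset B_{R+R^{-3/2}}\setminus B_R$, then
\[
\Prob\bigl(X_B(B_R\cup S)=0\bigr)=\det(A-T_S)=e^{-H(R)}\det(\Id-A^{-1/2}T_SA^{-1/2}).
\]
The positive operator $A^{-1/2}T_SA^{-1/2}$ has norm $\sup_f\|f\|_S^2/\|f\|^2_{\RR^d\setminus B_R}$. By \eqref{eq:shell}, this is at most $R^{-1/2}$. Hence
\[
-\log\Prob\bigl(X_B(B_R\cup S)=0\bigr)=H(R)+(1+O(R^{-1/2}))\,\mathfrak m(S),\qquad\mathfrak m(S)=\Tr(A^{-1}T_S).
\]
The measure $\mathfrak m$ is rotation invariant, so it is the product of $\sigma$ and a radial measure. Taking $S=B_{R+t}\setminus B_R$ and using \eqref{eq:incr}, we find $\mathfrak m(S)=(1+o(1))h(R)t$, uniformly in $0\le t\le R^{-3/2}$. Integration over directions gives $\mathfrak m(B_{R,\tau}\setminus B_R)=(1+o(1))h(R)\int\tau\,\dd\sigma$.
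\end{proof}

\section{The largest hole}\label{sec:largest}

\subsection{The Euclidean gas: Negative correlation}

The first inequality below is the negative correlation property used in \cite{BB}. The second bounds the size of the correlation. We write $K_S$ for the restriction of a kernel to $\mathrm L^2(S)$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

\begin{lem}[Correlation of vacuum events]\label{lem:neg}
Let $X$ be a determinantal process whose kernel $K$ is a locally trace class orthogonal projection, and put $v(S)=\Prob(X(S)=0)$. For disjoint bounded Borel sets $S,S'$, we have $v(S\cup S')\le v(S)v(S')$. If $v(S)v(S')>0$, then
\[
1-\frac{v(S\cup S')}{v(S)v(S')}\le\|(\Id-K_S)^{-1}\|\,\|(\Id-K_{S'})^{-1}\|\int_S\int_{S'}|K(x,y)|^2\,\dd x\,\dd y .
\]
\end{lem}

\begin{proof}
We may assume $v(S)v(S')>0$. Let $K_{S,S'}$ be the off-diagonal block of $K_{S\cup S'}$, and let
\[
G=(\Id-K_S)^{-1/2}K_{S,S'}(\Id-K_{S'})^{-1/2}.
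\]
Since $v(S)=\det(\Id-K_S)$, Schur's formula gives $v(S\cup S')=v(S)v(S')\det(\Id-GG^*)$. As $K\le\Id$, we have $\|G\|\le1$. So the last determinant lies between $1-\|G\|_2^2$ and $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:box}]
We follow \cite{BB}. Let $r=(d\log L/\kappa(\Lambda,\Omega))^{1/(d+1)}$ and $\eps\in(0,1)$. For large $L$, convexity shows that $x+(1+2\eps)r\Lambda$ contains $\lfloor x\rfloor+(1+\eps)r\Lambda$. By Theorem \ref{thm:ldp} and a union bound,
\[
\Prob(\mathcal R_L>(1+2\eps)r)\le L^{d-d(1+\eps)^{d+1}+o(1)}\longrightarrow0 .
\]
Conversely, place $L^{d-o(1)}$ disjoint translates of $(1-\eps)r\Lambda$ in $[0,L]^d$. The number of empty ones has mean $L^{d-d(1-\eps)^{d+1}+o(1)}$, which diverges. By Lemma \ref{lem:neg}, its variance is at most its mean. Hence it is positive with probability tending to $1$.
\end{proof}

\subsection{The harmonic ensemble: Ratios of Fredholm determinants}

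Multiply all distances on $M$ by $\lambda$, and call the result $M_\lambda$. From now on distances, volumes, open balls $B(x,r)$ and exponential maps refer to $M_\lambda$. Its volume is $V=\lambda^d\vol(M)$, the kernel becomes $K^\lambda=\lambda^{-d}E_\lambda$, and the covering radius becomes $\lambda\rho_\lambda$. Regard the radial function $K_B$ as a function of the distance. H\"ormander's local Weyl law \cite{Ho}, in the form recalled in \cite{CH}, states that
\begin{equation}\label{eq:weyl}
K^\lambda(x,y)=K_B(\dist(x,y))+O(1/\lambda)
\end{equation}
uniformly for $\dist(x,y)\le c\lambda$, where $c>0$ depends on $M$. In particular $n\sim\omega_dV/(2\pi)^d$.

The comparison in \cite{BB} bounds the difference of two hole probabilities by roughly the error in the kernel. Here the relevant probabilities are of order $\lambda^{-d}$, far below that error. We therefore estimate their ratio, as Feng and Wei \cite{FW} did in dimension one.

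\begin{lem}[Comparison]\label{lem:comp}
Let $1\le R=O((\log\lambda)^{1/(d+1)})$. Uniformly in $x\in M_\lambda$ and in Borel sets $S\subset B_{R+1}$,
\[
\frac{\Prob(X_\lambda(\exp_xS)=0)}{\Prob(X_B(S)=0)}=1+O(\lambda^{-1/2}),\qquad\|(\Id-K^\lambda_{\exp_xS})^{-1}\|\le\lambda^{o(1)} .
\]
\end{lem}

\begin{proof}
On $B_{R+1}$, the map $\exp_x$ has Jacobian $1+O(R^2/\lambda^2)$ and changes distances by $O(R^3/\lambda^2)$. Let $K$ be the restriction of $K_B$ to $S$. By \eqref{eq:weyl}, $K^\lambda_{\exp_xS}$ is unitarily equivalent to an operator $K+\Delta$ on $\mathrm L^2(S)$, where the kernel of $\Delta$ is $O(1/\lambda)$. Both $K$ and $K+\Delta$ are positive with continuous kernels, so their traces are the integrals of their diagonals. Thus
\[
\|\Delta\|_2+|\Tr\Delta|=O(R^d/\lambda),\qquad\|K\|_2=O(R^d).
\]
Inequality \eqref{eq:shell}, applied between the radii $0$ and $R+1$, gives $\|(\Id-K)^{-1}\|\le e^{(R+1)^2/4}$. This is $\lambda^{o(1)}$ because $d\ge2$.

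Set $G=(\Id-K)^{-1/2}\Delta(\Id-K)^{-1/2}$. Then $\|G\|_2\le\lambda^{-1+o(1)}$, and
\[
|\Tr G|=\bigl|\Tr\Delta+\Tr\bigl((\Id-K)^{-1}K\Delta\bigr)\bigr|\le|\Tr\Delta|+\|(\Id-K)^{-1}\|\,\|K\|_2\|\Delta\|_2\le\lambda^{-1+o(1)} .
\]
Hence $\log\det(\Id-G)=-\Tr G+O(\|G\|_2^2)=O(\lambda^{-1/2})$. Both claims now follow from
\[
\Id-K-\Delta=(\Id-K)^{1/2}(\Id-G)(\Id-K)^{1/2}.\qedhere
\]
\end{proof}

\subsection{The uncovered volume}

Fix $z\in\RR$. Write $h=h(R_\lambda)$ and $R=R_\lambda+z/h$, so that $h\sim h(R)$. Consider the uncovered set and its normalized volume,
\[
U=\{x\in M_\lambda:X_\lambda(B(x,R))=0\},\qquad Y=h^d\vol(U).
\]
By \eqref{eq:incr}, \eqref{eq:center} and Lemma \ref{lem:comp}, uniformly in $x$,
\begin{equation}\label{eq:onepoint}
h^d\,\Prob(x\in U)=(1+o(1))\,\frac{e^{-z}}{\alpha_dV}.
\end{equation}

For independent points, the components of such a set are known to resemble cells of a Poisson hyperplane tessellation \cite{Ha,Ja}. The same cells appear here. Let $(\theta_j,t_j)$ be a Poisson process on $\mathbb S^{d-1}\times(0,\infty)$ with intensity $\dd\sigma\,\dd t$, and let
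\[
Z=\{y\in\RR^d:y\cdot\theta_j\le t_j\text{ for all }j\}.
\]
This is the cell containing the origin in a stationary isotropic Poisson hyperplane tessellation. It is almost surely bounded, and its law is the volume-biased law of the typical cell. So $\E|Z|^{-1}$ is the mean number of cells per unit volume. This equals the mean number of vertices per unit volume (see \cite[Sections 10.3 and 10.4]{SW}), which gives
\begin{equation}\label{eq:cell}
\E\frac1{|Z|}=\frac1{2^dd!}\int|\det(\theta_1,\dots,\theta_d)|\,\dd\sigma^{\otimes d}=\alpha_d .
\end{equation}

\begin{lem}[One clump]\label{lem:clump}
Let $x=x_\lambda\in M_\lambda$, and let $Q$ be a Borel set with $B(x,1)\subset Q\subset B(x,R^2)$. Conditionally on $x\in U$, the variable $h^d\vol(U\cap Q)$ converges in law to $|Z|$.
\end{lem}

\begin{proof}
We use normal coordinates at $x$. Fix $A\ge1$ and $y_1,\dots,y_k\in B_A$. In these coordinates, the union of $B(x,R)$ and the balls $B(\exp_x(y_i/h),R)$ lies between two sets $B_{R,\tau_\pm}$ with
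\[
h\tau_\pm(\theta)=\max_i\,(y_i\cdot\theta)_++o(1),
\]
uniformly in $\theta$ and the $y_i$. Since $d\ge2$, we have $1/h=o(R^{-3/2})$. Lemmas \ref{lem:layer} and \ref{lem:comp} therefore give
\[
\Prob\bigl(\exp_x(y_i/h)\in U\text{ for all }i\bigm|x\in U\bigr)\longrightarrow\exp\Bigl(-\int\max_i\,(y_i\cdot\theta)_+\,\dd\sigma\Bigr).
\]
The limit is $\Prob(y_1,\dots,y_k\in Z)$. Integrating over the $y_i$, we see that the conditional moments of the bounded variable $h^d\vol(U\cap B(x,A/h))$ converge to those of $|Z\cap B_A|$. So this variable converges in law to $|Z\cap B_A|$.

It remains to bound the rest of $U\cap Q$. Let $y=\exp_x(rv)$ with $|v|=1$, and suppose first that $A/h\le r\le R$. If $\theta\cdot v\ge3/4$ and $R\le t\le R+r/8$, then
\[
|t\theta-rv|^2\le t^2-\tfrac32tr+r^2\le R^2-Rr/5\le(R-r/10)^2 .
\]
The distortion of distances is $o(1/h)$, so $\exp_x(t\theta)\in B(y,R)$. Apply Lemmas \ref{lem:layer} and \ref{lem:comp} with $\tau(\theta)=\min(r/8,R^{-3/2})\mathbf 1_{\theta\cdot v\ge3/4}$. We get
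\[
\Prob(y\in U\mid x\in U)\le2\exp\bigl(-ch\min(r,R^{-3/2})\bigr).
\]
Suppose now that $R\le r\le R^2$. The ball of radius $R/2$ centered at $\exp_x((r+R/2)v)$ is contained in $B(y,R)$ and disjoint from $B(x,R)$. By Lemmas \ref{lem:neg} and \ref{lem:comp},
\[
\Prob(y\in U\mid x\in U)\le2e^{-H(R/2)} .
\]
As $hR^{-3/2}\ge c\sqrt R$, the two bounds give
\[
\E\bigl[h^d\vol\bigl((U\cap Q)\setminus B(x,A/h)\bigr)\bigm|x\in U\bigr]\le C\int_{|y|>A}e^{-c|y|}\,\dd y+Ch^dR^{2d}e^{-c\sqrt R}.
\]
We let $\lambda\to\infty$ and then $A\to\infty$.
\end{proof}

We also need negative association, proved by Lyons \cite{Ly} for determinantal processes whose kernel is a locally trace class positive contraction. It states that two bounded decreasing functions of the configuration, depending on disjoint regions, have nonpositive covariance.

\begin{lem}[Compound Poisson limit]\label{lem:compound}
For every $s>0$,
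\[
\lim_{\lambda\to\infty}\E e^{-sY}=\exp\Bigl(-\frac{e^{-z}}{\alpha_d}\,\E\frac{1-e^{-s|Z|}}{|Z|}\Bigr).
\]
\end{lem}

\begin{proof}
Cover $M$, up to a null set, by finitely many disjoint open sets, each relatively compact in a chart. In each of them, take the cubes of a coordinate grid of mesh $R^{3/2}/\lambda$ that it contains, and remove from each cube a margin of width $R^{5/4}/\lambda$. For large $\lambda$, this gives blocks $Q_i\subset M_\lambda$ of diameter less than $R^2$, at mutual distances greater than $2R$. The points $x$ such that $B(x,1)$ lies in a block fill a volume $(1-o(1))V$. Put $Y_i=h^d\vol(U\cap Q_i)$. By \eqref{eq:onepoint}, $\E|Y-\sum_iY_i|\to0$.

We first show that the blocks decouple. The $Y_i$ are decreasing functions of the configuration in disjoint regions. Let $W=\sum_{i<j}Y_i$. By negative association, the function
\[
(u,v)\mapsto\Prob(W>u,Y_j>v)-\Prob(W>u)\Prob(Y_j>v)
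\]
is nonpositive. Its integral over $(0,\infty)^2$ is $\Cov(W,Y_j)$, and its integral against $s^2e^{-s(u+v)}$ is $\Cov(e^{-sW},e^{-sY_j})$. Summing over $j$ gives Newman's inequality \cite{Ne},
\begin{equation}\label{eq:newman}
\Bigl|\E e^{-s\sum_iY_i}-\prod_i\E e^{-sY_i}\Bigr|\le s^2\sum_{i<j}|\Cov(Y_i,Y_j)| .
\end{equation}
By \eqref{eq:onepoint} and Lemmas \ref{lem:neg} and \ref{lem:comp},
\[
\sum_{i<j}|\Cov(Y_i,Y_j)|\le\frac{\lambda^{o(1)}}{V^2}\iint_{M_\lambda^2}\Bigl(\int_{B(x,R)}\int_{B(y,R)}|K^\lambda|^2\Bigr)\dd x\,\dd y\le\frac{\lambda^{o(1)}R^{2d}}{V^2}\iint_{M_\lambda^2}|K^\lambda|^2 .
\]
The last integral equals $n=O(V)$, because $K^\lambda$ is a projection of rank $n$. So the right side of \eqref{eq:newman} tends to $0$.

We now evaluate the product. The function $\psi(y)=(1-e^{-sy})/y$ extends to a bounded continuous function on $[0,\infty)$, and
\[
1-\E e^{-sY_i}=\E[Y_i\psi(Y_i)]=h^d\int_{Q_i}\Prob(x\in U)\,\E[\psi(Y_i)\mid x\in U]\,\dd x .
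\]
Each of these terms is $O(R^{2d}/V)$. Lemma \ref{lem:clump} holds along arbitrary sequences. Hence the conditional expectation tends to $\E\psi(|Z|)$, uniformly over $i$ and over the $x$ with $B(x,1)\subset Q_i$. By \eqref{eq:onepoint},
\[
\sum_i(1-\E e^{-sY_i})\longrightarrow\frac{e^{-z}}{\alpha_d}\,\E\psi(|Z|),
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gumbel}]
By \eqref{eq:cell}, the limit in Lemma \ref{lem:compound} tends to $\exp(-e^{-z})$ as $s\to\infty$. If $\lambda\rho_\lambda<R$, then $Y=0$. Therefore
\[
\limsup_{\lambda\to\infty}\Prob\bigl(h(\lambda\rho_\lambda-R_\lambda)<z\bigr)\le\exp(-e^{-z}).
\]
Let $\delta>0$. If $\lambda\rho_\lambda\ge R+\delta/h$, then $U$ contains a ball of radius $\delta/h$, and $Y\ge\omega_d\delta^d/2$ for large $\lambda$. So
\[
\Prob(\lambda\rho_\lambda<R+\delta/h)\ge\E e^{-sY}-e^{-s\omega_d\delta^d/2}.
\]
Letting $\lambda\to\infty$ and then $s\to\infty$, we obtain
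\[
\liminf_{\lambda\to\infty}\Prob\bigl(h(\lambda\rho_\lambda-R_\lambda)<z+\delta\bigr)\ge\exp(-e^{-z}).
\]
Since $z$ and $\delta$ are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cover}]
By Theorem \ref{thm:gumbel}, $\lambda\rho_\lambda/R_\lambda\to1$ in probability. We check that this ratio has bounded moments. Fix a $1$-net of $M_\lambda$ with $O(V)$ points. From each net point, fix a minimizing geodesic to a farthest point of $M_\lambda$.

Suppose that $\lambda\rho_\lambda>uR_\lambda$ with $u\ge8$. Then some net point is at distance at least $uR_\lambda-1$ from $X_\lambda$, and its geodesic is at least that long. The balls of radius $R_\lambda$ centered on this geodesic at distances $2jR_\lambda$, $0\le j\le u/2-1$, are disjoint and empty. By \eqref{eq:onepoint} with $z=0$, each is empty with probability at most $1/V$. Lemma \ref{lem:neg} then gives, for large $\lambda$,
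\[
\Prob(\lambda\rho_\lambda>uR_\lambda)\le CV^{2-u/2}\le Ce^{-u}.
\]
So $\lambda\rho_\lambda/R_\lambda\to1$ in every $\mathrm L^p$. It remains to substitute $R_\lambda\sim(\log n/\kappa_d)^{1/(d+1)}$ and $\lambda\sim2\pi(n/(\omega_d\vol(M)))^{1/d}$.
\end{proof}

\end{document}
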